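\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\title[Exotic IRS\MakeLowercase{s} in every rank one group]{Exotic invariant random subgroups in every rank one Lie group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{ithm}{Theorem}
\newtheorem{icor}[ithm]{Corollary}
\newtheorem{iquest}[ithm]{Question}
\newtheorem*{defstar}{Definition}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{defn}[subsection]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\sub}{\mathrm{Sub}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\gen}[1]{\langle #1\rangle}

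\begin{document}

\begin{abstract}
Abert, Bergeron, Biringer, Gelander, Nikolov, Raimbault and Samet constructed ergodic invariant random subgroups (IRSs) of $\SO(n,1)$ that are not induced from lattices, and asked whether $\SU(n,1)$ has any. We show that every simple Lie group of real rank one has continuum many. This includes $\Sp(n,1)$, $n\geq2$, and $F_4^{-20}$, whose lattices are all arithmetic.

Using the existence of a non-sofic group, we arrange that the examples are not even weak limits of convex combinations of induced IRSs. They are built as random free products. The same construction shows that every torsion-free convex cocompact subgroup is, up to conjugacy, a free factor of a discrete ergodic IRS.
\end{abstract}
\maketitle

\section*{Introduction}

\subsection*{Induced and exotic invariant random subgroups}

Throughout, $G$ is a connected, noncompact simple Lie group with trivial center and $X$ is its symmetric space. The closed subgroups of $G$ form a compact space $\sub_G$ in the Chabauty topology. An \emph{invariant random subgroup} (IRS) is a conjugation invariant Borel probability measure on $\sub_G$, or a random subgroup with such a law.

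A lattice $\Lambda<G$ gives an IRS $\mu_\Lambda$, the law of $g^{-1}\Lambda g$ for a uniformly random coset $\Lambda g$. If $H_0$ is an IRS of $\Lambda$ independent of $g$, then $g^{-1}H_0g$ is also an IRS of $G$, said to be \emph{induced} from $\Lambda$.

\begin{defstar}
A discrete ergodic IRS is \emph{exotic} if it is not induced from any lattice.
\end{defstar}

In higher rank there are no exotic IRSs, by the Nevo--Stuck--Zimmer theorem \cite{SZ,NZ,ABB1}. In rank one the lattices themselves have many IRSs, see for instance \cite{BGK,Rai}, and the problem is whether $G$ has any others. For $\SO(n,1)$ this was settled in \cite{ABB2}. The exotic examples there come from random pants decompositions when $n=2$, from doubly degenerate surface groups when $n=3$, and from aperiodic gluings along totally geodesic hypersurfaces when $n\geq3$. These methods are special to constant curvature. In particular, the other rank one spaces have no totally geodesic real hypersurfaces.

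The authors of \cite{ABB2} asked whether $\SU(n,1)$ has exotic IRSs. They also observed that their examples are weak limits of lattice IRSs, and asked whether all discrete ergodic IRSs are. Gelander \cite{Gel} recently answered the second question negatively in every rank one group. His counterexamples are induced from normal subgroups of cocompact lattices. As far as we know, no exotic IRS has been found outside real hyperbolic geometry, and in no $G$ has a discrete IRS been shown to lie outside the closed convex hull of the induced ones.

\subsection*{Exotic IRSs in rank one}

Our main result supplies both.

\begin{ithm}[see \S\ref{sec:exotic}]\label{main}
If $G$ has real rank one, then it has continuum many ergodic IRSs $\mu$ with the following properties.
\begin{enumerate}
\item For $\mu$-a.e.\ $H$, the group $H$ is discrete and free, the injectivity radius of $H\backslash X$ is bounded below, and $H$ is not contained in any lattice of $G$.
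\item The measure $\mu$ is not a weak limit of convex combinations of IRSs induced from lattices.
\end{enumerate}
\end{ithm}

To obtain (2) we use the recent theorem that there is a finitely generated non-sofic group; see \cite{OAI} and \cite[Theorem 1.3]{FF}. The existence of continuum many ergodic IRSs satisfying (1) does not depend on that theorem, and so neither does the following.

\begin{icor}
The group $G$ has an exotic IRS if and only if it has real rank one.
\end{icor}

Taking preimages gives exotic IRSs in every finite cover of $G$. This answers the question of \cite{ABB2} about $\SU(n,1)$, for all $n$.

\subsection*{Random free products}

Our examples are free products, and there is a great deal of freedom in the choice of factors.

\begin{ithm}[see \S\ref{sec:cc}]\label{cc}
Suppose that $G$ has real rank one and that $\Gamma<G$ is nontrivial, torsion-free and convex cocompact. Then there is a nontrivial discrete ergodic IRS of $G$ that is almost surely a free product of conjugates of $\Gamma$.
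\end{ithm}

For example, $\Gamma$ may be generated by any hyperbolic element. So discrete IRSs of $\Sp(n,1)$, $n\geq2$, and of $F_4^{-20}$ can have transcendental traces. The arithmeticity theorem of Corlette and Gromov--Schoen \cite{Cor,GS} therefore does not extend from lattices to IRSs.

Here is the idea of the construction. Grow a ball in $X$, and let translates of the convex hull of the limit set of $\Gamma$ appear at random along its boundary. Each time one appears, add the corresponding conjugate of $\Gamma$ to the group, and continue to grow the ball in the new quotient. For the group to stay discrete, the translates must be kept apart. For its law to be invariant, this must be done in a way that does not remember the center of the ball.

We achieve both by cancellation. We add auxiliary compact sets, some of them with negative weight, so that the signed weight of the possible arrivals is always zero. This gives a consistent family of signed measures. Once the negative sets are forgotten, the measures become positive, by a form of the Lov\'asz local lemma.

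The last step is modeled on Shearer's measure \cite{Sh,SS} and its continuum version due to Hofer-Temmel \cite{HT}; in those works the ambient space is fixed. The geometry we need is a Klein--Maskit type combination lemma with uniform constants. Its inductive proof is in the spirit of the windmills of Dahmani--Guirardel--Osin \cite{DGO}. In \S\ref{sec:exotic}, the way we extract permutations from a lattice is close to the argument of \cite{Gel}. The additional point there is an obstruction that passes from a discrete group to every discrete group containing it.

\subsection*{Further questions}

In the gluing examples of \cite{ABB2}, the injectivity radius is also bounded above. Our method does not give this, since any given ball misses all the convex sets with positive probability.

\begin{iquest}
Does every rank one group have an exotic IRS whose quotients have injectivity radius bounded above?
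\end{iquest}

We also do not know whether the IRSs constructed for Theorem \ref{cc} are limits of lattices when $G$ is locally isomorphic to $\SO(n,1)$ or $\SU(n,1)$.

\section{Blocks and their free products}

\subsection{Notation}
From now on $G$ has real rank one and $X$ is scaled to have curvature at most $-1$. We fix $o\in X$ and write $B(x,r)$ for a closed ball. The nearest point projection to a nonempty closed convex set $C$ is denoted by $\pi_C$. It is $1$-Lipschitz. Since geodesic quadrilaterals are uniformly slim, there is a $\delta>0$ such that for all $C$ and all $a,b\in X$,
\begin{equation}\label{P1}
\begin{gathered}
\text{if } d(\pi_Ca,\pi_Cb)\geq\delta \text{ or } a\in C, \text{ then}\\
[a,b]\text{ passes within }\delta\text{ of both }\pi_Ca\text{ and }\pi_Cb.
\end{gathered}
\end{equation}
In particular, a convex set that does not come within $\delta$ of $C$ projects to a set of diameter at most $\delta$. Applying \eqref{P1} to $[a,b]$ and then to $[\pi_Cb,a]$ gives
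\begin{equation}\label{P2}
d(a,b)\geq d(a,C)+d(\pi_Ca,\pi_Cb)+d(b,C)-4\delta
\quad\text{if } d(\pi_Ca,\pi_Cb)\geq\delta .
\end{equation}
Set $R=100\delta$.

\begin{defn}
A \emph{block} is a pair $c=(C,\Gamma)$, where $C\subset X$ is nonempty, closed and convex, $\Gamma<G$ is a discrete group preserving $C$, and $d(z,\gamma z)\geq R$ for all $z\in\partial C$ and all $\gamma\in\Gamma\setminus\{1\}$.
\end{defn}

Here $\partial C$ is the topological boundary in $X$, and $\Gamma$ may be trivial. Metric statements about a block refer to its convex set. The group $G$ acts on blocks by $gc=(gC,g\Gamma g^{-1})$.

Given a tuple $S=(c_1,\ldots,c_k)$ of blocks $c_i=(C_i,\Gamma_i)$, let $H_S$ be the group generated by the $\Gamma_i$. The \emph{configuration} $\gen S$ generated by $S$ is the set of all $H_S$-translates of the $c_i$, and $X_S$ is the union of their convex sets. We call $S$ \emph{sparse} if
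$$d(C_i,hC_j)\geq R\quad\text{for all } i,j \text{ and } h\in H_S,\text{ unless } i=j\text{ and }h\in\Gamma_i.$$
In that case every ball meets only finitely many blocks of $\gen S$. A \emph{move} replaces one entry $c_j$ by $hc_j$, where $h$ lies in the group generated by the $\Gamma_i$ with $i\neq j$. Moves preserve $H_S$, $\gen S$ and sparseness.

Fix $x\in X$ and put $r_j=d(x,C_j)$ and $z_j=\pi_{C_j}x$. Write $H_j$ and $X_j$ for the group and the set associated with $(c_1,\ldots,c_j)$. We call $S$ \emph{$x$-reduced} if $r_1\leq\cdots\leq r_k$ and
$$d(H_{j-1}x,C_j)=r_j,\qquad d(X_{j-1},C_j)\geq R\qquad\text{for all }j.$$
Any sparse tuple can be made $x$-reduced: apply moves that bring a block strictly closer to $x$ for as long as possible, and then reorder. The next lemma includes the converse.

\begin{lem}\label{comb}
Let $S=(c_1,\ldots,c_k)$ be $x$-reduced.
\begin{enumerate}
\item[(a)] The tuple $S$ is sparse, and $H_k=H_{k-1}*\Gamma_k$.
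\item[(b)] If $g\in H_k$ and $d(x,gC_i)\leq r_k$, then $g\in H_{k-1}\Gamma_i$.
\item[(c)] If $g\in H_k\setminus H_{k-1}$, there are $h_0\in H_{k-1}$ and $\gamma\in\Gamma_k\setminus\{1\}$ such that the projections of $x$ and $gx$ to $h_0C_k$ lie within $4\delta$ of $h_0z_k$ and $h_0\gamma z_k$, respectively.
\item[(d)] The projection of $X_{k-1}\cup H_{k-1}x$ to $C_k$ is contained in $B(z_k,4\delta)$.
\end{enumerate}
\end{lem}

\begin{proof}
We induct on $k$, for all base points at once. The case $k=1$ is immediate. Let $k\geq2$, and write $C=C_k$, $z=z_k$, $r=r_k$ and $H=H_{k-1}$. Call the sets $hC_i$ with $h\in H$ and $i<k$ \emph{old}. Note that $x\notin C_j$ for $j\geq 2$, since otherwise $r_1=0$ and $x\in C_1\cap C_j$.

For $h\in H$, call a segment $[hx,y]$ \emph{minimal} if its length is $d(Hx,y)$. By hypothesis $[x,z]$ is minimal. If $i<k$, then repeated use of (b) for initial segments of $S$ gives $d(Hx,C_i)=d(H_{i-1}x,C_i)=r_i$. So all the segments $[hx,hz_i]$ are minimal too.

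\smallskip\noindent\emph{Step 1: minimal segments.}
Let $h\in H_j\setminus H_{j-1}$ with $1\le j<k$, and let $E=E(h)=h_0C_j$ be the old set given by (c). We claim that either $x,hx\in E$, or else
\begin{equation}\label{short}
\begin{aligned}
d(\pi_Ey,\pi_Ehx)&\geq20\delta&&\text{whenever $[x,y]$ is minimal, and}\\
d(\pi_Ey,\pi_Ex)&\geq20\delta&&\text{whenever $[hx,y]$ is minimal.}
\end{aligned}
\end{equation}
If $x\in C_j$, then $j=1$ and $E=C_1$ contains $x$ and $hx$. Otherwise $h_0z_j$ and $h_0\gamma z_j$ are at least $R$ apart. Suppose that $d(\pi_Ey,\pi_Ehx)<20\delta$. Then $\pi_Ey$ is within $24\delta$ of $h_0\gamma z_j$, so
$$d(Hx,y)\leq r_j+24\delta+d(y,E).$$
On the other hand $d(\pi_Ex,\pi_Ey)\geq R-28\delta$, so \eqref{P2} gives $d(x,y)\geq r_j+68\delta+d(y,E)$. Hence $[x,y]$ is not minimal. The second line of \eqref{short} is proved symmetrically.

\smallskip\noindent\emph{Step 2: projections to $C$.}
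Let $\Omega$ be the set of points $u$ such that $[z,u]$ passes within $\delta$ of an old set. We claim that
\begin{equation}\label{omega}
\pi_C(\Omega)\subset B(z,4\delta).
\end{equation}
Given $u\in\Omega$, let $a$ be the first point of $[z,u]$ within $\delta$ of an old set, and call that set $C'=hC_i$. We first show that $d(x,C')\leq r+10\delta$.

Choose $h$ within its coset $h\Gamma_i$ so that $h\in H_j$ with $j$ as small as possible. If $h=1$ there is nothing to show. Otherwise let $E=E(h)=h_0C_j$. The choice of $h$ rules out $h\in h_0\Gamma_i$, so $d(E,C')\geq R$ by (a) for $k-1$. Thus neither $[z,a]$ nor $C'$ comes within $\delta$ of $E$, and the points $p=\pi_Ez$ and $p'=\pi_E(hz_i)$ are at most $3\delta$ apart.

Apply Step 1 to $[x,z]$ and $[hx,hz_i]$. Either $x,hx\in E$, or both $d(p,\pi_Ex)$ and $d(p',\pi_Ehx)$ are at least $17\delta$. In each case \eqref{P1} shows that $[x,z]$ passes within $\delta$ of $p$, and that $[hx,hz_i]$ passes within $4\delta$ of $p$. As $[x,z]$ is minimal, $d(x,p)\leq d(hx,p)+2\delta$. Therefore
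$$d(x,C')\leq d(hx,p)+d(p,hz_i)+2\delta\leq r_i+10\delta\leq r+10\delta .$$

Now let $x'=\pi_{C'}x$. A point $y\in[x,x']$ satisfies both $d(y,C)\geq r-d(x,y)$ and $d(y,C)\geq R-d(y,x')$. Adding these gives $d(y,C)\geq45\delta$. The set $C'$ is at distance at least $R$ from $C$. The segment $[a,u]$ is at distance at least $R-\delta$ from $C$, because $d(\cdot,C)$ is convex on $[z,u]$ and vanishes at $z$. So each of $[x,x']$, $C'$ and $[a,u]$ projects to a subset of $C$ of diameter at most $\delta$. Since $d(a,C')\leq\delta$, this proves \eqref{omega}.

\smallskip\noindent\emph{Step 3: the action of $H$.}
Let $h\in H\setminus\{1\}$. The tuple $(c_1,\ldots,c_{k-1})$ is sparse, so it can be made $z$-reduced. As $z$ lies in no old set, (c) with base point $z$ gives an old set $E$ with $d(\pi_Ez,\pi_Ehz)\geq R-8\delta$.

If $u\notin\Omega$, then $[hz,hu]$ does not come within $\delta$ of $E$. So $d(\pi_Ez,\pi_Ehu)\geq R-9\delta$, and $hu\in\Omega$ by \eqref{P1}. Likewise, the projections of $C$ and $hC$ to $E$ are at least $R-10\delta$ apart, so \eqref{P2} applies to them. We get
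\begin{equation}\label{ping}
h(X\setminus\Omega)\subset\Omega\qquad\text{and}\qquad d(C,hC)\geq R.
\end{equation}
Since $C$ is disjoint from $\Omega$, we have $hC\subset\Omega$. Also $hx\in\Omega$, by Step 1 with $y=z$ and \eqref{P1}. Hence $\Omega^+=\Omega\cup\{x\}$ contains $X_{k-1}$, $Hx$ and all $hC$ with $h\in H\setminus\{1\}$. Together with \eqref{omega}, this proves (d).

\smallskip\noindent\emph{Step 4: ping-pong.}
For $\gamma\in\Gamma_k\setminus\{1\}$, the set $\gamma\Omega^+$ projects into $B(\gamma z,4\delta)$, so it is disjoint from $\Omega$. Let $w=\gamma_1h_1\cdots h_{n-1}\gamma_n$, where $n\geq1$ and all $\gamma_i\in\Gamma_k$ and $h_i\in H$ are nontrivial. By \eqref{ping} we have $w\Omega^+\subset\gamma_1\Omega^+$. Using \eqref{P2}, for all $u,v\in\Omega^+$ we get
\begin{equation}\label{pong}
\pi_C(wu)\in B(\gamma_1z,4\delta),\qquad d(v,wu)\geq d(v,C)+R-12\delta .
\end{equation}
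For $g=h_0wh_n$ with $h_0,h_n\in H$, take $v=h_0^{-1}x$ and $u=h_nx$. This proves (c). It also shows that $gx\neq x$, so the product is free.

For (b), choose $g$ within $g\Gamma_i$ to have as few letters from $\Gamma_k$ as possible. If $g\notin H$, then $g=h_0wh_n$ with $h_nC_i\subset\Omega^+$, and \eqref{pong} with $v=h_0^{-1}x$ gives $d(x,gC_i)>r$.

For sparseness, choose $g$ in the same way within $\Gamma_ig\Gamma_j$. If $g\in H$, the required statement about $d(C_i,gC_j)$ follows from the inductive hypothesis, the assumption $d(X_{k-1},C)\geq R$, or \eqref{ping}. Otherwise $g=h_0wh_n$, where $h_0^{-1}C_i$ and $h_nC_j$ lie in $\Omega^+$ and at distance at least $R$ from $C$. Then \eqref{pong} gives $d(C_i,gC_j)\geq R$.
\end{proof}

\begin{cor}\label{disc}
Let $S$ be sparse, $y\in X$ and $h\in H_S\setminus\{1\}$. If $d(y,hy)<R/2$, then some block $(C,\Gamma)\in\gen S$ has $y\in C$ and $h\in\Gamma$. In particular, $H_S$ is discrete.
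\end{cor}

\begin{proof}
Make $S$ $y$-reduced and suppose $h\in H_j\setminus H_{j-1}$. If $y\notin C_j$, then Lemma \ref{comb}(c) gives $d(y,hy)\geq R-8\delta$. So $y\in C_j$, which forces $j=1$ and $h\in\Gamma_1$. Discreteness follows because $y$ lies in at most one block.
\end{proof}

\section{A general construction of IRSs}

The Chabauty topologies on closed sets and on closed subgroups make the set of blocks a standard Borel space. The elements of a discrete group can be listed by Borel functions of the group, so the conditions on tuples considered below are Borel. A measure on blocks is \emph{locally finite} if, for every ball, the blocks meeting it have finite mass.

\begin{thm}\label{general}
Let $m$ be a $G$-invariant, locally finite Borel measure on the space of blocks. There is a random sequence of blocks $(C_i,\Gamma_i)$ with $\Gamma_i\neq\{1\}$, possibly finite or empty, such that the group $H$ generated by the $\Gamma_i$ is a discrete IRS and the following hold.
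\begin{enumerate}
\item The group $H$ is the free product of the $\Gamma_i$. Every nontrivial element of $H$ that moves some point by less than $R/2$ is conjugate into some $\Gamma_i$.
\item A Borel set of blocks with nontrivial groups contains a term of the sequence with positive probability if and only if it has positive $m$-measure.
\end{enumerate}
\end{thm}

The plan is as follows. In \S\ref{sec:explore} we list the generators of a configuration in the order in which a growing ball finds them. We show that whether a block may come next depends only on a bounded part of it. In \S\ref{sec:balance} we cancel these bounded parts against compact blocks of negative weight. The IRS is assembled in \S\ref{sec:assemble}.

\subsection{Explorations}\label{sec:explore}
Consider a family of balls $B_t=B(x_t,t)$, $t\geq0$, where $t\mapsto x_t$ is $\frac12$-Lipschitz. For $y\in X$, let $f(y)$ be the unique $t$ with $d(y,x_t)=t$. Then $f$ is continuous, $B_t=\{f\leq t\}$, and the interior of $B_t$ is $\{f<t\}$. An \emph{exploration} is such a family, together with a Borel linear order on $X$ in which points with smaller $f$ come first. Two balls $B(x,r)$ and $B(x',r')$ belong to a common exploration whenever $r'\geq r+2d(x,x')$.

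Fix an exploration. Every nonempty closed convex set $C$ has a first point $z(C)$, which is the only $z\in C$ with $z=\pi_C(x_{f(z)})$. By convexity, this equation depends only on the part of $C$ near $z$. The \emph{germ} of $C$, or of a block $(C,\Gamma)$, is the pair
$$\big(z(C),\ C\cap B(z(C),R)\big).$$
One block \emph{precedes} another if its first point comes strictly earlier.

A tuple $S$ is \emph{normal} if it is sparse and none of its blocks is preceded by one of its own $H_S$-translates. Subtuples of normal tuples are normal. A block $c=(C,\Gamma)$ is \emph{admissible} after a normal tuple $S$ if
\begin{enumerate}
\item[(i)] every block of $S$ precedes $c$,
\item[(ii)] no $H_S$-translate of $c$ precedes $c$, and
\item[(iii)] $d(C,X_S)\geq R$.
\end{enumerate}

\begin{lem}\label{adm}
Let $c=(C,\Gamma)$ be admissible after a normal tuple $S$. Then $(S,c)$ is normal, its group is $H_S*\Gamma$, and every block of $\gen{S,c}$ that precedes $c$ lies in $\gen S$. Moreover, every block with the same germ as $c$ is admissible after $S$.
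\end{lem}

\begin{proof}
Put $z=z(C)$, $t=f(z)$ and $x=x_t$. By (i) the blocks of $S$ meet $B_t$, and by (ii) we have $d(H_Sx,C)=d(x,C)=t$. So if we make $S$ $x$-reduced as above and then append $c$, the result is $x$-reduced.

Lemma \ref{comb}(a) shows that $(S,c)$ is sparse with group $H_S*\Gamma$. By Lemma \ref{comb}(b), if a translate of an entry of $(S,c)$ under this group meets $B_t$, then it is an $H_S$-translate of that entry. This applies to every translate that precedes $c$. The first assertion now follows from (i), (ii) and the normality of $S$.

Suppose that $C'$ has the same germ as $C$. It clearly satisfies (i). For $u\in X_S\cup H_Sx$, Lemma \ref{comb}(d) places $\pi_Cu$ in the interior of $B(z,R)$. A local minimum of $d(u,\cdot)$ on a convex set is global, so $\pi_{C'}u=\pi_Cu$. This gives (iii). It also gives $C'\cap hB_t=C\cap hB_t$ for all $h\in H_S$, since both sides are empty or both are the point $\pi_C(hx)$. This gives (ii).
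\end{proof}

For a configuration $\CC$ and a ball $B$, let $\CC|_B$ be the configuration generated by the blocks of $\CC$ that meet $B$. Lemma \ref{adm} has three consequences.
\begin{enumerate}
\item[(N1)] A tuple listed in increasing order is normal if and only if each entry is admissible after the preceding ones.
\item[(N2)] If $S$ is normal, then $\gen S|_{B_t}=\gen{S_t}$, where $S_t$ consists of the entries meeting $B_t$. Indeed, if the last entry misses $B_t$, then every block of $\gen S$ that meets $B_t$ precedes it, so we can discard it and repeat.
\item[(N3)] A sparse tuple $S$ can be made normal by moves that replace blocks by earlier ones. Indeed, only finitely many such moves can be made in succession, and when none is left (N1) applies. The $j$th entry of the result is necessarily the first block in the orbit $H_Sc_j$.
\end{enumerate}

\subsection{Cancellation and positivity}\label{sec:balance}
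The two lemmas below provide the negative weights, and show that they do no harm if they are small.

\begin{lem}\label{balance}
There are $G$-invariant, locally finite measures $m_0$ and $m_1$, carried by blocks with trivial group and diameter at most some $D<\infty$, with the following property. For any exploration, $m+m_0$ and $m_1$ agree on every Borel set of blocks in which membership depends only on the germ.
\end{lem}

\begin{proof}
Let $\mathcal N\subset X$ be a uniformly random translate of an orbit of a cocompact lattice. Its law is $G$-invariant, and it has boundedly many points in each unit ball. There is also a constant $\rho$ such that every point of $X$ is within $\rho$ of $\mathcal N$. For a block $(C,\Gamma)$ and a finite set $I\subset\mathcal N$, put
$$C_I=C\cap\bigcap_{p\in I}B(p,\rho+R),$$
so that $C_\emptyset=C$. We consider only those $I$ with $C_I\neq\emptyset$. Define $m_1$ by summing the Dirac masses at $(C_I,\{1\})$ over all $I$ of odd size, averaging over $\mathcal N$, and integrating against $m$. Define $m_0$ in the same way using nonempty $I$ of even size. Both measures are invariant. They are locally finite, because a given ball meets boundedly many of the $C_I$, and meets none unless it meets $C$.

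Now fix $C$, $\mathcal N$ and an exploration. For each $z\in X$ choose $p(z)\in\mathcal N$ within $\rho$ of $z$. Given $I$, let $z=z(C_I)$, and let $I'$ be the symmetric difference of $I$ and $\{p(z)\}$. Since $B(z,R)\subset B(p(z),\rho+R)$, the sets $C_I$ and $C_{I'}$ agree in $B(z,R)$. Hence they have the same first point and the same germ. So $I\mapsto I'$ is an involution that changes parity and preserves germs. The lemma follows by integration, the term $I=\emptyset$ accounting for $m$.
\end{proof}

The next lemma is a form of the continuum local lemma; compare \cite{SS,HT}. We include a proof.

\begin{lem}\label{LLL}
Let $(A,\sigma)$ be a finite measure space with a measurable symmetric relation, called \emph{conflict}. Suppose that the elements in conflict with any given element have mass at most $1/5$. Then
$$Z=\sum_{j\geq0}\frac{(-1)^j}{j!}\,\sigma^{\otimes j}\{(K_1,\ldots,K_j):\text{no two entries conflict}\}>0.$$
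\end{lem}

\begin{proof}
For measurable $u:A\to[0,1]$, let $Z(u)$ be the same sum with $\sigma$ replaced by $u\sigma$. This is a Lipschitz function of $u$ in the supremum norm. Let $u^K$ be obtained by setting $u$ equal to zero on the elements in conflict with $K$. Termwise differentiation gives
$$\frac{d}{dt}Z(u+tv)=-\int v(K)\,Z\big((u+tv)^K\big)\,d\sigma(K).$$
Suppose that $Z(u)>0$ and $Z(u^K)\leq3Z(u)$ for all $K$ and all $u\leq s$. This is true for $s=0$. Integrating the derivative of $\log Z$ along the segments from $0$ to $u$ and from $u^K$ to $u$, we find that for $u\leq s$,
$$Z(u)\geq e^{-3\sigma(A)},\qquad Z(u^K)\leq e^{3/5}Z(u)\leq 2Z(u).$$
By the Lipschitz property, the supposition then holds for $s+\epsilon$, where $\epsilon>0$ does not depend on $s$. So it holds for $s=1$.
\end{proof}

\subsection{The proof of Theorem \ref{general}}\label{sec:assemble}
Put $m^+=\lambda(m+m_0)$ and $m^-=\lambda m_1$. Here $\lambda>0$ is so small that the blocks meeting a ball of radius $D+R$ have $m^-$-mass at most $1/5$. We attach signs to blocks, and regard $m^+$ as a measure on positive blocks and $m^-$ as a measure on negative ones. Negative blocks always have trivial group and diameter at most $D$. Signs play no role in the definition of a normal tuple.

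\smallskip\noindent\emph{Step 1: consistency.}
Fix an exploration. Let $M_t$ be the sum over $n\geq0$ of the restriction of $(m^+-m^-)^{\otimes n}$ to the increasing normal $n$-tuples whose blocks all meet $B_t$. Equivalently, we may allow all orderings and divide by $n!$, so $M_t$ has finite total variation.

Fix all entries of such a tuple but the last. By (N1) and Lemma \ref{adm}, whether a block can be the last entry depends only on its germ. By Lemma \ref{balance}, the possible last entries therefore have signed mass zero. The same is true if we also require the last entry to miss $B_s$, for a given $s<t$. By Fubini's theorem, $M_t$ has total mass $1$, contributed by the empty tuple, and the map $S\mapsto S_s$ pushes $M_t$ forward to $M_s$.

Let $\PP_t$ be the image of $M_t$ under the map that sends a tuple to the configuration generated by its positive entries. It has total mass $1$. By (N2), the map $\CC\mapsto\CC|_{B_s}$ pushes $\PP_t$ forward to $\PP_s$.

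\smallskip\noindent\emph{Step 2: positivity.}
Write $B=B_t$, and let $S$ be a normal tuple of positive blocks meeting $B$. Let $\widetilde A(S)$ be the set of negative blocks that meet $H_SB$ and are at distance at least $R$ from $X_S$. Let $A(S)\subset\widetilde A(S)$ consist of those not preceded by any of their $H_S$-translates; these all meet $B$. Say that $K$ and $K'$ conflict if $d(K,hK')<R$ for some $h\in H_S$.

If $T$ is a tuple of negative blocks meeting $B$, then $(S,T)$ is normal if and only if the entries of $T$ lie in $A(S)$ and no two of them conflict. Necessity is clear, since $(S,T)$ has the same group as $S$. For sufficiency, list the entries of $(S,T)$ in increasing order and apply (N1). It follows that $\PP_t$ is the image under $S\mapsto\gen S$ of the measure
\begin{equation}\label{formula}
\sum_{n\geq0}\frac1{n!}\,Z(S)\,d(m^+)^{\otimes n}(S)
\end{equation}
on normal tuples of positive blocks meeting $B$. Here $Z(S)$ is the sum in Lemma \ref{LLL} for the space $(A(S),m^-)$.

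Every $H_S$-orbit in $\widetilde A(S)$ meets $A(S)$, because $H_S$ is discrete and negative blocks are compact. If $K\in A(S)$, then $(S,K)$ is sparse, so the translates $hK$, $h\in H_S$, are pairwise disjoint. Thus $H_S$ acts freely on $\widetilde A(S)$, and $A(S)$ contains exactly one point of each orbit.

Each element of $A(S)$ that conflicts with a given $K$ has a translate within distance $R$ of $K$. Since $m^-$ is invariant, these elements have mass at most $1/5$. Lemma \ref{LLL} gives $Z(S)>0$, so $\PP_t$ is a probability measure.

\smallskip\noindent\emph{Step 3: independence of the exploration.}
We claim that $\PP_t$ depends only on the ball $B$. The set $\widetilde A(S)$ and the conflict relation depend only on $\gen S$ and $B$, and the relation is $H_S$-invariant in each variable. Replacing $A(S)$ by another Borel fundamental domain therefore leaves $Z(S)$ unchanged. So $Z(S)$ depends only on $\gen S$ and $B$.

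Now take two explorations containing $B$. By (N3), replacing each entry by the first block of its orbit in the second exploration is a bijection between the two sets of normal $n$-tuples meeting $B$. This bijection preserves $\gen S$, and at each tuple it is a composition of moves.

All moves are realized by countably many Borel maps of the form $c_j\mapsto hc_j$, where $h$ is a Borel function of the other entries. Each of these maps is a bijection preserving $(m^+)^{\otimes n}$, by Fubini's theorem and the invariance of $m^+$. Our bijection is piecewise a composition of such maps, so it too preserves $(m^+)^{\otimes n}$. The claim follows from \eqref{formula}.

We may thus write $\PP_B$ for $\PP_t$. Translating an exploration by $g\in G$ shows that $g_*\PP_B=\PP_{gB}$.

\smallskip\noindent\emph{Step 4: the limit.}
By Kolmogorov's extension theorem, there are random configurations $\CC_1\subset\CC_2\subset\cdots$ such that $\CC_n$ has law $\PP_{B(o,n)}$ and $\CC_{n+1}|_{B(o,n)}=\CC_n$. Let $\CC$ be their union. Any ball $B$ belongs to a common exploration with $B(o,n)$ for large $n$, so $\CC|_B=\CC_n|_B$ has law $\PP_B$. Then for $g\in G$, the configuration $(g\CC)|_B=g(\CC|_{g^{-1}B})$ also has law $\PP_B$. Hence $g\CC$ and $\CC$ have the same law.

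Let $H$ be generated by the groups of all blocks in $\CC$. It is discrete by Corollary \ref{disc}, so it is an IRS. Use the exploration by balls centered at $o$. By (N2) and (N3), the increasing normal tuples generating the $\CC_n$ are initial segments of a single sequence. Discard the terms with trivial group. Then (1) follows from Lemma \ref{adm} and Corollary \ref{disc}. Part (2) follows from \eqref{formula}, since $Z>0$ and every tuple of length one is normal. \qed

\subsection{The proof of Theorem \ref{cc}}\label{sec:cc}
We first explain how to make blocks. Suppose that a discrete group $\Gamma$ preserves a closed convex set $C_0$, and that its nontrivial elements have translation length at least $\epsilon>0$. Choose $L>R$ with $R/\cosh(L-R)<\epsilon$, and let $C$ be the closed $L$-neighborhood of $C_0$.

Then $(C,\Gamma)$ is a block. Indeed, if $z\in\partial C$ and $d(z,\gamma z)<R$, then $[z,\gamma z]$ stays at distance at least $L-R$ from $C_0$. In that region $\pi_{C_0}$ shrinks lengths by a factor of at least $\cosh(L-R)$. So $\gamma$ moves $\pi_{C_0}z$ by less than $\epsilon$, and hence $\gamma=1$.

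Apply this to the group $\Gamma$ of Theorem \ref{cc}, with $C_0$ the convex hull of its limit set. Let $m$ be the image of the invariant measure on $G/\Gamma$ under $g\Gamma\mapsto g(C,\Gamma)$. It is locally finite because $\Gamma\backslash C$ is compact. The IRS given by Theorem \ref{general} is almost surely a free product of conjugates of $\Gamma$, and it is nontrivial with positive probability. A suitable ergodic component is the required IRS. \qed

\section{Exoticity}\label{sec:exotic}

Fix a finitely generated infinite group $Q$. We will define open sets $O_n\subset\sub_G$, consisting of discrete groups in which the $n$-ball of a Cayley graph of $Q$ can be seen. Different points of this ball are told apart by translation lengths, so they cannot become identified in a larger discrete group. If $Q$ is not sofic, a random conjugate of a lattice rarely lies in $O_n$ when $n$ is large. On the other hand, Theorem \ref{general} will give an IRS that lies in all the $O_n$ with positive probability.

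\subsection{Notation}
Let $k=\dim X$, and let $F$ be a free group on letters $a_1,\ldots,a_q$. Take $q$ large enough that there is a surjection $F\to Q$, $w\mapsto\bar w$, whose kernel $N$ contains $a_1,\ldots,a_k$. Recall that $Q$ is \emph{sofic} if for all $r$ and $\epsilon>0$ there is an action of $F$ on a nonempty finite set in which a proportion at least $1-\epsilon$ of the points $v$ have the following property: a word of length at most $r$ fixes $v$ if and only if it lies in $N$.

Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition at $o$, so that $\mathfrak p\cong T_oX$. Choose pairwise non-proportional unit vectors $\xi_1,\ldots,\xi_q\in\mathfrak p$, the first $k$ of which form a basis. Fix $\ell>0$, and let $\alpha_i=\exp(\ell\xi_i)$, a hyperbolic element of translation length $\ell$. We write $g\cdot\tau$ for the conjugation action of $G$ on $G^k$, and put $\tau_0=(\alpha_1,\ldots,\alpha_k)$.

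\begin{lem}\label{rigid}
There is an open neighborhood $U_0$ of $\tau_0$ such that $H^k\cap U_0$ has at most one point for every discrete $H<G$. Moreover, if $\tau_n\to\tau_0$ and $g_n\cdot\tau_n\to\tau_0$, then $g_n\to1$.
\end{lem}

\begin{proof}
If the first statement fails, there are discrete groups $H_n$ that contain tuples tending to $\tau_0$, as well as nontrivial elements tending to $1$. A Chabauty limit of the $H_n$ is then non-discrete and contains $\alpha_1,\ldots,\alpha_k$. For $i\leq k$ its Lie algebra is invariant under $\mathrm{Ad}\,\alpha_i$, hence under $\mathrm{ad}\,\xi_i$, which is diagonalizable over $\mathbb R$. As $\mathfrak p$ generates the simple algebra $\mathfrak g$, the limit is $G$. But by the Zassenhaus lemma \cite[Theorem 8.16]{Rag}, a limit of discrete groups has nilpotent identity component.

For the second statement, note that the fixed points in $\partial_\infty X$ of a hyperbolic element vary continuously, and that $G$ acts properly on triples of distinct boundary points. So $(g_n)$ is bounded. Any limit point commutes with $\alpha_1,\ldots,\alpha_k$, and so preserves their oriented axes. It therefore fixes $o$ and a basis of $T_oX$, and is trivial.
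\end{proof}

\subsection{Graphs associated with discrete groups}
By Lemma \ref{rigid}, we can choose a compact neighborhood $W$ of $1\in G$ containing no nontrivial subgroup, and an open neighborhood $U$ of $\tau_0$, such that
\begin{align}
&g\cdot U\cap U\neq\emptyset\ \Longrightarrow\ g\in W,\label{W1}\\
&(\alpha^{-1}W\alpha)\cdot U\subset U_0\quad\text{for all }\alpha\in\{1,\alpha_1^{\pm1},\ldots,\alpha_q^{\pm1}\}.\label{W2}
\end{align}
A \emph{vertex} of a discrete group $H$ is a tuple $\tau\in H^k$ that lies in $g\cdot U$ for some $g\in G$. We call such a $g$ a \emph{frame} of $\tau$. By \eqref{W1}, all frames of $\tau$ then lie in $gW$.

For vertices $\tau,\tau'$ of $H$, write $\tau a_i^{\pm1}=\tau'$ if $\tau$ has a frame $g$ such that $g\alpha_i^{\pm1}$ is a frame of $\tau'$. There is at most one such $\tau'$, since by \eqref{W2} any two candidates lie in a common conjugate of $U_0$. So each $a_i$ acts as a partial bijection of the vertices, with inverse $a_i^{-1}$, and this action commutes with conjugation by $H$. For a reduced word $w$, we define $\tau w$ letter by letter.

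Call a vertex $\tau$ \emph{$n$-good} if $\tau w$ is defined for all reduced words of length at most $n$, and for any two such words $w,w'$:
\begin{itemize}
\item if $\bar w=\bar w'$, then $\tau w$ and $\tau w'$ are conjugate under $H$;
\item if $\bar w\neq\bar w'$, then the first entries of $\tau w$ and $\tau w'$ have different translation lengths.
\end{itemize}
Let $O_n$ be the set of discrete groups that have an $n$-good vertex in $U$, and put $O_\infty=\bigcap_nO_n$. It is immediate from the definition that
\begin{equation}\label{mono}
H\in O_n,\quad H<H',\quad H'\text{ discrete}\quad\Longrightarrow\quad H'\in O_n .
\end{equation}

Each $O_n$ is open. To see this, suppose $H_j\to H\in O_n$. The $H_j$ are eventually discrete, as $G$ has no small subgroups. Approximate the finitely many tuples $\tau w$, and the conjugating elements in the definition, by elements of $H_j$. Having a given frame is an open condition, and so is inequality of translation lengths. Each conjugacy identity persists by Lemma \ref{rigid}, because its two sides eventually lie in one conjugate of $U_0$.

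\begin{prop}\label{lattices}
No lattice lies in $O_\infty$. If $Q$ is not sofic, then
$$\epsilon_n:=\sup\{\mu_\Lambda(O_n):\Lambda<G\text{ a lattice}\}\longrightarrow0 .$$
\end{prop}

\begin{proof}
Let $V$ be the set of $\Lambda$-conjugacy classes of vertices of a lattice $\Lambda$, and let $V_n\subset V$ consist of the $n$-good classes. The letters $a_i$ act on $V$ by partial bijections, and $V_{n+1}a_i^{\pm1}\subset V_n$. If $v\in V_n$ and $w,w'$ have length at most $n$, then $vw=vw'$ exactly when $\bar w=\bar w'$.

For each $v\in V$ pick a representative $\tau_v$ and a frame $g_v$. Let $W_0$ be an open neighborhood of $1$ with $W_0W_0^{-1}\subset W$. We claim that the sets $\gamma g_vW_0$, for $\gamma\in\Lambda$ and $v\in V$, are pairwise disjoint. Suppose that $\gamma g_vW_0$ meets $g_{v'}W_0$. Then $\gamma\cdot\tau_v$ and $\tau_{v'}$ both lie in $g_{v'}\cdot U_0$, so they are equal. Hence $v=v'$ and $\gamma$ centralizes $\tau_v$. By \eqref{W1} the centralizer is a subgroup contained in $g_vWg_v^{-1}$, so $\gamma=1$. This proves the claim, and gives
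$$|V|\,\vol(W_0)\leq\vol(\Lambda\backslash G).$$
In particular $V$ is finite. If $V_n\neq\emptyset$, then $V$ is at least as large as the $n$-ball in $Q$. Since $Q$ is infinite, $\Lambda\notin O_\infty$.

If $g^{-1}\Lambda g\in O_n$, then $g$ is a frame of an $n$-good vertex of $\Lambda$, so $g\in\Lambda g_vW$ for some $v\in V_n$. Thus $\mu_\Lambda(O_n)=0$ if $V$ is empty, and otherwise
$$\mu_\Lambda(O_n)\leq\frac{\vol(W)}{\vol(W_0)}\cdot\frac{|V_n|}{|V|}.$$

Suppose that the non-increasing sequence $\epsilon_n$ does not tend to zero. Then there is a $b>0$ such that for all $r,J\geq1$, some lattice has $|V_{Jr}|\geq b|V|>0$. For this lattice there is a $j<J$ with $|V_{(j+1)r}|\geq b^{1/J}|V_{jr}|$. Restrict each partial bijection to those points of $V_{jr}$ that it maps into $V_{jr}$, and extend it arbitrarily to a permutation of $V_{jr}$. This defines an action of $F$.

A path of length at most $r$ that starts at $v\in V_{(j+1)r}$ never leaves $V_{jr}$. So a word of length at most $r$ fixes such a $v$ if and only if it lies in $N$. Since $b^{1/J}\to1$ as $J\to\infty$, the group $Q$ is sofic.
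\end{proof}

\subsection{Randomly perturbed Schottky groups}\label{sec:seed}
For $s\geq0$ let
$$\tau(s)=\big(\exp((\ell+s)\xi_1),\alpha_2,\ldots,\alpha_k\big).$$
Choose $\eta\in(0,1]$ so that $\exp(s'\xi_1)\cdot\tau(s)\in U$ for all $s,s'\in[0,\eta]$. Give $\Theta=[0,\eta]^Q$ the product of the uniform probability measures. For $\theta\in\Theta$, define $\phi=\phi_\theta:F\to G$ by $\phi(1)=1$ and
$$\phi(wa_1)=\phi(w)\,\alpha_1\exp(\theta(\bar w)\xi_1),\qquad\phi(wa_i)=\phi(w)\,\alpha_i\quad(i\geq2).$$
Writing $\theta^w$ for the shifted function $\theta(\bar w\,\cdot)$, we have
\begin{equation}\label{cocycle}
\phi_\theta(ww')=\phi_\theta(w)\,\phi_{\theta^w}(w').
\end{equation}
In particular $\phi(nw)=\phi(n)\phi(w)$ for $n\in N$. So $\Gamma_\theta=\phi(N)$ is a group, and it preserves $\phi(F)o$.

Along a reduced word, the points $\phi(w)o$ form a broken geodesic. Its segments have length in $[\ell,\ell+1]$, and its angles are bounded below in terms of the $\xi_i$ alone. From now on let $\ell\geq\ell_0$, where $\ell_0$ is large enough that all such paths satisfy
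\begin{equation}\label{qi}
d(\phi(w)o,\phi(w')o)\geq\tfrac\ell2\,|w^{-1}w'|.
\end{equation}
Then $\Gamma_\theta\cong N$ is discrete and free, and its nontrivial elements have translation length at least $\ell/2$.

The sets $\phi_\theta(F)o$ are also uniformly quasi-convex. In pinched negative curvature, the closed convex hull of a quasi-convex set lies in a neighborhood of it whose radius depends only on the constants involved \cite[\S2.5]{Bow}. Thickening the hull as in \S\ref{sec:cc}, we obtain a block $c_\theta=(C_\theta,\Gamma_\theta)$ with $C_\theta$ at uniformly bounded distance from $\phi_\theta(F)o$.

By \eqref{cocycle}, the formula $(g,\theta)w=(g\phi_\theta(w),\theta^w)$ defines an action of $F$ on $G\times\Theta$. It is free and proper by \eqref{qi}, it commutes with the left action of $G$, and it preserves the product measure because $G$ is unimodular. The map $(g,\theta)\mapsto gc_\theta$ is constant on orbits, again by \eqref{cocycle}. Let $m$ be the image under this map of the measure on $(G\times\Theta)/F$.

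The measure $m$ is $G$-invariant. It is also locally finite: if $gC_\theta$ meets a given ball, then the orbit of $(g,\theta)$ has a point whose first coordinate lies in a fixed compact set.

\begin{lem}\label{seed}
The blocks whose group lies in $O_\infty$ have positive $m$-measure.
\end{lem}

\begin{proof}
Almost every $\theta$ is injective; fix such a $\theta$. For $w\in F$ put $\tau_w=\phi(w)\cdot\tau(\theta(\bar w))$. The $i$th entry of $\tau_w$ is $\phi(wa_i)\phi(w)^{-1}=\phi(wa_iw^{-1})$, which lies in $\Gamma_\theta$. By the choice of $\eta$, the element $\phi(w)$ is a frame of $\tau_w$, and $\phi(w)\alpha_i$ is a frame of $\tau_{wa_i}$ for every $i\leq q$. Hence $\tau_1w=\tau_w$ for all $w$.

If $w'=nw$ with $n\in N$, then $\tau_{w'}=\phi(n)\cdot\tau_w$. The first entry of $\tau_w$ has translation length $\ell+\theta(\bar w)$, which determines $\bar w$. So $\tau_1$ is $n$-good for every $n$. Therefore $g\Gamma_\theta g^{-1}\in O_\infty$ whenever $g\cdot\tau_1\in U$, and this holds for all $g$ near $1$.
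\end{proof}

\subsection{The proof of Theorem \ref{main}}
Apply Theorem \ref{general} to the measure $m$ of \S\ref{sec:seed}. Almost surely, the resulting discrete group $H$ is a free product of conjugates of groups $\Gamma_\theta$. So it is free, and each of its nontrivial elements moves every point by at least $\min(\ell,R)/2$. By Lemma \ref{seed} and \eqref{mono}, $H$ lies in $O_\infty$ with positive probability. Choose an ergodic component $\mu_\ell$ that has the same almost sure properties and satisfies $\mu_\ell(O_\infty)>0$.

By ergodicity, $\mu_\ell$-a.e.\ $H$ is conjugate to a group in $O_\infty$. By \eqref{mono} and Proposition \ref{lattices}, it is not contained in a lattice. This proves (1), for any infinite $Q$.

Now take $Q$ to be non-sofic. If $\nu$ is induced from a lattice $\Lambda$, then a $\nu$-random group is contained in a $\mu_\Lambda$-random one. So \eqref{mono} gives
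$$\nu(O_n)\leq\mu_\Lambda(O_n)\leq\epsilon_n .$$
Since $O_n$ is open, the inequality $\nu(O_n)\leq\epsilon_n$ passes to weak limits of convex combinations. It fails for $\mu_\ell$ when $n$ is large, because $\epsilon_n\to0$ while $\mu_\ell(O_n)\geq\mu_\ell(O_\infty)>0$. This proves (2).

Finally we vary $\ell\in[\ell_0,\infty)$. Since $\alpha_2\in\Gamma_\theta$, the $\mu_\ell$-random group almost surely contains an element of translation length exactly $\ell$. Suppose that one IRS $H$ had law $\mu_\ell$ for uncountably many $\ell$. Then there would be a compact set $K\subset G$, and infinitely many $\ell$, such that $H\cap K$ contains an element of translation length $\ell$ with probability at least $1/2$. With probability at least $1/2$, infinitely many of these events would occur together, contradicting discreteness. So $\ell\mapsto\mu_\ell$ is countable-to-one, and its image has the cardinality of the continuum. \qed

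\end{document}
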